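\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\poly}{\operatorname{poly}}

\title{Linear-Size Steiner Tree Sparsifiers\\ for Planar and Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study vertex sparsification for network design. Given an edge-weighted graph $G$ with $k$ terminals, the task is to find one small graph that preserves, up to a factor $1+\eps$, the cost of a minimum Steiner tree for each of the $2^k$ subsets of terminals.

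We show that every planar graph has such a sparsifier with $O(k/\eps^{O(1)})$ vertices. It is a topological minor of $G$, and it can be computed deterministically in time $O(n/\eps^{O(1)})$. The classical bound, from the theorem of Borchers and Du, is $k^{2^{O(1/\eps)}}$, and near-linear bounds were known only for subsets of size two. For graphs excluding any fixed minor we obtain sparsifiers with $O_\eps(k)$ vertices and edges. Both the approximation and the restriction on the graph are necessary: storing the exact costs takes $2^{k-2}$ bits even in planar graphs, and in general graphs the exponent of $k$ must grow with $1/\eps$.
\end{abstract}

\section{Introduction}

A network is often much larger than the set of sites that it serves. \emph{Vertex sparsification} replaces the network by a graph whose size depends only on the number of these sites, called \emph{terminals}, and which behaves like the original as far as the terminals can tell. The most studied versions preserve distances, cuts or flows. In network design the basic quantity is a different one, namely the cost of connecting a set of terminals to each other.

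For an edge-weighted graph $G$ and $S\subseteq V(G)$, let $\st_G(S)$ be the least weight of a connected subgraph that contains $S$. Given $G$ and a set $T$ of $k$ terminals, we look for a small graph $H$ with $T\subseteq V(H)$ and
\begin{equation}\label{eq:goal}
\forall S\subseteq T,\qquad \st_G(S)\le \st_H(S)\le (1+\eps)\,\st_G(S).
\end{equation}
Such a graph is built once, before the demands are known. It can then stand in for $G$ in Steiner tree, Steiner forest, group Steiner tree and their prize-collecting versions.

For $|S|=2$, condition~\eqref{eq:goal} asks to preserve distances, and here planar graphs are well understood. Exact distances are preserved by a minor with $O(k^4)$ vertices, and approximate ones require a minor with $\Omega(k/\eps)$ vertices~\cite{KNZ14}. The upper bound $\tilde O(k^2/\eps^2)$ of Cheung, Goranci and Henzinger~\cite{CGH16} was reduced to near-linear by Chang, Krauthgamer and Tan~\cite{CKT22} for planar emulators, and by Chang and Conroy~\cite{CC25} for minors. However, distances do not determine Steiner costs. A triangle with edges of length $2$ and a star with three edges of length $1$ give the same distances on three terminals, but their Steiner costs are $4$ and $3$.

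Much less is known for larger subsets. By the theorem of Borchers and Du~\cite{BD97}, it suffices to keep an optimal tree for every subset of at most $2^{\lceil1/\eps\rceil}$ terminals. This gives size $k^{2^{O(1/\eps)}}$ in every graph, and it underlies the approximate kernel of Lokshtanov, Panolan, Ramanujan and Saurabh~\cite{LPRS17}. For planar graphs, Pilipczuk, Pilipczuk, Sankowski and van Leeuwen~\cite{PPSL18} preserve the Steiner trees of all subsets of one face. Their guarantees are in terms of the perimeter of that face. In weighted graphs the error is additive in the perimeter, and it is the weight of the output that is bounded, not its size. This leaves the question of whether all Steiner trees of a planar graph can be compressed as well as its distances.

\paragraph{Notation.}
Graphs are undirected and simple, with positive edge weights $w$, and are connected unless stated otherwise. We write $n=|V(G)|$ and $k=|T|$. The notation $O_\eps(\cdot)$ hides factors depending on $\eps$, and $\tilde O(\cdot)$ hides polylogarithmic factors. Arithmetic on weights, including rounding to a power of two, has unit cost.

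\subsection{Main Results}

We answer this question with a sparsifier of linear size that is computed in linear time.

\begin{theorem}\label{thm:main}
Let $G$ be an $n$-vertex planar graph with $k$ terminals, and let $0<\eps<1$. There is a topological minor $H$ of $G$ with $O(k/\eps^{O(1)})$ vertices that satisfies~\eqref{eq:goal}. Each edge of $H$ has the weight of the path of $G$ that it represents. Such a minor can be computed deterministically in time $O(n/\eps^{O(1)})$.
\end{theorem}

By the lower bound of~\cite{KNZ14}, the size is optimal up to the exponent of $1/\eps$. That exponent is a large constant, and we do not try to reduce it. The bounds involve neither $\log k$ nor the ratio between the edge weights. Table~\ref{tab} compares the theorem with earlier work.

\begin{table}[h]\centering\small
\begin{tabular}{lllll}
Preserves & Distortion & Size & Requirement & Reference\\\hline
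pairs & $1$ & $O(k^4)$ & minor & \cite{KNZ14}\\
pairs & $1+\eps$ & $\Omega(k/\eps)$ & minor & \cite{KNZ14}\\
pairs & $1+\eps$ & $\tilde O(k/\eps^{O(1)})$ & planar & \cite{CKT22}\\
pairs & $1+\eps$ & $\tilde O_\eps(k)$ & minor & \cite{CC25}\\\hline
all subsets & $1$ & at least $2^{k-2}$ bits & none & Theorem~\ref{thm:lower}\\
all subsets & $1+\eps$ & $k^{2^{O(1/\eps)}}$ & minor & \cite{BD97} with \cite{KNZ14}\\
all subsets & $1+\eps$ & $O(k/\eps^{O(1)})$ & minor & Theorem~\ref{thm:main}
\end{tabular}
\caption{Vertex sparsifiers of planar graphs.}\label{tab}
\end{table}

Linear size is also possible in every proper minor-closed class. Here the dependence on $\eps$ is worse, and the sparsifier need not be a minor.

\begin{theorem}\label{thm:minor}
Fix $s\ge4$. For every $K_s$-minor-free graph $G$ with $k$ terminals and every $0<\eps<1$, there is a graph $H$ with $k\cdot 2^{2^{O(1/\eps)}}$ vertices and edges that satisfies~\eqref{eq:goal}. Its vertices are vertices of $G$, and each edge $uv$ has weight $\dist_G(u,v)$.
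\end{theorem}

Neither theorem extends to exact costs or to all graphs, in any representation.

\begin{theorem}\label{thm:lower}
Consider a data structure that reports $\st_G(S)$ for a query $S\subseteq T$, without access to $G$.
\begin{enumerate}
\item If the answers are exact and $k\ge3$, it needs $2^{k-2}$ bits in the worst case, even when $G$ is planar and all terminals lie on the outer face.
\item If the answers lie in $[\st_G(S),(1+\eps)\st_G(S)]$, where $\eps<1/t$ and $3\le t\le k$, it needs $\binom kt$ bits in the worst case on general graphs.
\end{enumerate}
\end{theorem}

\subsection{Algorithmic Applications}

A subgraph $F$ of $G$ partitions $T$ into the classes of terminals that it connects. Call this partition $\pi(F)$. A \emph{terminal connection problem} asks to minimize $w(F)+\phi(\pi(F))$, where the penalty $\phi$ takes values in $[0,\infty]$ and does not increase when two classes are merged. All the problems named above have this form.

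\begin{corollary}\label{cor:app}
In time $O(n/\eps^{O(1)})$, a planar graph with $k$ terminals can be reduced to a planar graph $H$ with $O(k/\eps^{O(1)})$ vertices such that, for every terminal connection problem and every $\alpha\ge1$, an $\alpha$-approximate solution in $H$ yields a $(1+\eps)\alpha$-approximate solution in $G$.
\end{corollary}

In the language of lossy kernelization~\cite{LPRS17}, each such problem has a $(1+\eps)$-approximate kernel on planar graphs with a number of vertices linear in $k$, and one kernel serves all of them. In particular, the exponent of $k$ does not depend on $\eps$. Schemes with this property are called size-efficient, and their existence for Steiner problems in general graphs has been asked for a related parameter~\cite{DFK21}. We make no claim about kernels for a single instance in general graphs.

\subsection{Technical Contributions}

We separate two questions: where a tree may branch, and how its branch points are joined.

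\paragraph{Where to branch.}
A \emph{support} is a set of vertices that contains the branch points of a near-optimal tree for every subset of terminals. A support of size $\poly(k/\eps)$ follows from~\cite{PPSL18} without much difficulty. The main new step reduces it to near-linear size (Section~\ref{sec:support}). We partition the graph into $O(k)$ cells, each bounded by four shortest paths to nearest terminals, and place polylogarithmically many portals on these paths. Moving a point $x$ of such a path to a portal costs about $\eps\dist(x,T)$.

A tree may cross cell boundaries far too often to pay this price at every crossing. We therefore pay only at the first and the last crossing between consecutive branch points. The middle part is replaced by a shortest path, which needs no branch point. The payments add up to $O(\eps)$ times the weight of the tree. Every remaining fragment lies in one cell, and there the polynomial bound is applied to the few portals of that cell.

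\paragraph{How to join the branch points.}
It remains to preserve the distances within the support without making any tree cheaper. An arbitrary emulator does not guarantee this, as the triangle and the star show, so we construct a subgraph. Sections~\ref{sec:holes} and~\ref{sec:split} do so when the terminals lie on few faces, with no dependence on the edge weights. This part adapts techniques of Chang, Krauthgamer and Tan~\cite{CKT22}: cutting along a closest balanced pair, cutting around a cluster when there are many distance scales, and merging holes with $\eps$-covers. We need only a subquadratic size bound, which allows short and complete proofs.

\paragraph{From subquadratic to linear.}
A piece of an $r$-division has $O(\sqrt r)$ boundary vertices, so any subquadratic sparsifier shrinks it. Repeated shrinking of pieces was also used in~\cite{CKT22}. We choose the piece sizes so that the errors and the running times both form convergent series (Section~\ref{sec:boot}). The argument is applied twice, first to distances and then to Steiner trees.

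\paragraph{Minor-free graphs.}
Here we replace cells by a weak coloring order on the clusters of a shortcut partition. The order selects nodes of a tree at which the tree breaks into fragments, and there are only linearly many possibilities for the set of ends of a fragment (Section~\ref{sec:minor}).

\subsection{Related Work}

Cutting a planar graph open along a tree is the first step of the approximation schemes for subset TSP~\cite{Kle06} and Steiner tree~\cite{BKM09}. Those schemes construct a light subgraph for one given instance. Our cells are a variant of the decomposition of a planar Voronoi diagram by spokes, as used by Marx and Pilipczuk~\cite{MP15}. The charging of branch points to paths towards leaves goes back to~\cite{BD97}, and nets were used to isolate one distance scale at a time in~\cite{LW21}, among other places.

In minor-free graphs, linear-size emulators for pairs follow from the tree covers of~\cite{CCL24}. Our proof of Theorem~\ref{thm:minor} is in the spirit of the closure lemmas for sparse unweighted graphs~\cite{EKM19}. Weak coloring numbers were brought to minor-free metrics by Bourneuf and Pilipczuk~\cite{BP25}. For near-linear sparsifiers that preserve planar cuts, see~\cite{CT25,FGM26}.

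\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$. We omit the subscript in $\dist_G$ and $\st_G$ when the graph is clear. A disconnected graph is handled one component at a time. We often prove a distortion of $1+O(\eps)$, which suffices after rescaling $\eps$.

\paragraph{Sparsifiers.}
An \emph{instance} is a pair $(G,T)$. A subgraph $H\subseteq G$ containing $T$ is a \emph{Steiner $\eps$-sparsifier} if $\st_H(S)\le e^\eps\st_G(S)$ for all $S\subseteq T$. It is a \emph{distance $\eps$-sparsifier} if this holds whenever $|S|=2$. We measure $H$ by its \emph{cycle rank} $\mu(H)$, which is $|E(H)|-|V(H)|$ plus the number of components.

To \emph{prune} $H$, delete the components without terminals and repeatedly delete non-terminal leaves. The \emph{nodes} of a pruned graph are its terminals and its vertices of degree at least three. They divide the graph into paths and cycles, called \emph{links}. If there are $q$ links and $z$ non-terminal nodes, then $q\le\mu(H)+k+z$ and $3z\le2q$. Hence
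\begin{equation}\label{eq:links}
q\le 3(\mu(H)+k).
\end{equation}
To \emph{suppress} $H$, replace every link by an edge of the same weight, and then remove loops and all but the lightest of any parallel edges. The result is a topological minor with $O(\mu(H)+k)$ vertices and the same Steiner costs on $T$. A pruned tree with $k$ terminals has fewer than $2k$ nodes and links.

\paragraph{Shortest paths and portals.}
We break ties by an infinitesimal perturbation of the weights, so that shortest paths are unique. Two shortest paths then meet in a subpath or not at all. On a path of length $L$, one can greedily choose at most $L/\delta$ vertices so that every vertex is within distance $\delta$ of a chosen vertex or of the first vertex. We call this choosing \emph{portals at spacing $\delta$}.

\begin{theorem}[{Thorup~\cite[Lemma~3.4]{Tho04}}]\label{thm:cover}
For a vertex $a$ and a shortest path $P$, one can compute in polynomial time a set of $O(1/\eps)$ vertices of $P$, called an \emph{$\eps$-cover} of $a$, such that for every $x\in P$ some $y$ in the set has $\dist(a,y)+\dist(y,x)\le(1+\eps)\dist(a,x)$.
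\end{theorem}

\paragraph{Divisions and bricks.}
We use two more results on planar graphs. The first is stated in~\cite{KMS13} for triangulations. To obtain the form below, triangulate, give each original edge to one piece, and discard the added edges.

\begin{theorem}[Klein--Mozes--Sommer~\cite{KMS13}]\label{thm:rdiv}
For every $r\le n$ above some constant, the edges of an $n$-vertex plane graph can be partitioned in time $O(n)$ into $O(n/r)$ \emph{pieces} with $O(r)$ vertices each. Every piece has $O(\sqrt r)$ \emph{boundary vertices}. They lie on $O(1)$ faces of the piece and include all vertices that it shares with other pieces.
\end{theorem}

A \emph{brick} is a connected plane graph $B$ whose outer face is bounded by a simple cycle $\partial B$.

\begin{theorem}[{Pilipczuk--Pilipczuk--Sankowski--van Leeuwen~\cite[Theorem~1.7]{PPSL18}}]\label{thm:brick}
Given a weighted brick $B$ and $\eps>0$, one can compute in time $\poly(1/\eps)|B|\log|B|$ a subgraph $H\supseteq\partial B$ of weight at most $\poly(1/\eps)\,w(\partial B)$ with the following property. If a forest $F\subseteq B$ connects some set of pairs of vertices of $\partial B$, then $H$ contains a forest of weight at most $w(F)+\eps\,w(\partial B)$ that connects the same pairs.
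\end{theorem}

\paragraph{Scales.}
For $X\subseteq V(G)$, a graph \emph{over $X$} is a graph with vertices in $X$ in which every edge $uv$ has weight $\dist_G(u,v)$. The next lemma holds in all graphs.

\begin{lemma}\label{lem:scales}
Given $(G,T)$, an integer $t\ge2$ and $0<\eps<1$, one can compute in polynomial time a spanning tree $\mathcal N$ over $T$ and sets $T_i\subseteq T$, $i\in\mathbb Z$, with $\sum_i|T_i|=O(k\log(t/\eps))$ and the following property. For every $S\subseteq T$ with $2\le|S|\le t$ there are $i$ and $S'\subseteq T_i$ such that
\begin{itemize}
\item $|S'|\le|S|$ and $2^{i-2}\le\diam(S')\le2^{i+1}$;
\item $\st(S')\le(1+4\eps)\st(S)$; and
\item edges of $\mathcal N$ of total weight at most $4\eps\st(S)$ join every terminal of $S$ to $S'$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $N_j=T$ when $2^j$ is below the least distance between terminals. For larger $j$, let $N_j$ be a maximal subset of $N_{j-1}$ with pairwise distances greater than $2^j$. Give each point of $N_{j-1}\setminus N_j$ a parent in $N_j$ within distance $2^j$. These edges form $\mathcal N$. Every terminal reaches $N_j$ by a path in $\mathcal N$ of length at most $2^{j+1}$.

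Put $\ell=4+\lceil\log(t/\eps)\rceil$. Let $T_i$ consist of the points of $N_{i-\ell}$ that have another point of $N_{i-\ell}$, a \emph{partner}, within distance $2^{i+1}$. Points of $T_i\cap N_{i+2}$ are more than $2^{i+2}$ apart, so their partners are distinct and lie outside $N_{i+2}$. Thus $|T_i|\le2|N_{i-\ell}\setminus N_{i+2}|$, and $\sum_i|T_i|\le2(\ell+2)k$.

Given $S$, choose $i$ with $2^{i-1}<\diam(S)\le2^i$, and let $S'$ be the set of points of $N_{i-\ell}$ reached from $S$. Each point moves by at most $2^{i-\ell+1}\le2^{i-3}$. This gives the bounds on $\diam(S')$, and hence $S'\subseteq T_i$. The total length of the paths is at most $t2^{i-\ell+1}\le4\eps\st(S)$, which gives the other two claims.
\end{proof}

\section{Distance Sparsifiers for Instances with Few Holes}\label{sec:holes}

In an \emph{$h$-hole instance}, the graph is drawn on a sphere from which $h$ open discs, the \emph{holes}, have been removed. Each terminal is given by a \emph{stub}: a curve from the boundary of a hole to a vertex. Stubs avoid the graph and each other, except at their end vertices. A plane graph with terminals on $h$ faces gives such an instance. We allow several stubs to end at the same vertex, and count them as different terminals at distance zero. In a one-hole instance the stubs give the terminals a cyclic order.

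\begin{theorem}\label{thm:holes}
For every $h$ there is a constant $c$ such that every $h$-hole instance with $k$ terminals has a distance $\eps$-sparsifier of cycle rank $O(k^{3/2}\eps^{-c})$. It can be computed in time polynomial in the size of the instance and $1/\eps$.
\end{theorem}

\subsection{Splitting and Gluing}

Let $u,u'$ be terminals of a connected one-hole instance, let $P$ be their shortest path, and choose some inner vertices of $P$ as \emph{portals}. The path and the two stubs divide the disc into two closed discs. These contain connected subgraphs $G_1,G_2$ with $G_1\cup G_2=G$ and $G_1\cap G_2=P$. To \emph{split} along $P$ is to pass to the one-hole instances on $G_1$ and $G_2$. Each receives the terminals whose stubs lie on its side, together with stubs at $u$, at $u'$ and at each portal.

An excursion from $G_1$ into $G_2$ starts and ends on $P$. Hence the shortest path between two vertices of $G_1$ lies in $G_1$, and the same holds for $G_2$. Distances are therefore unchanged in all instances obtained by repeated splitting. If there are $p$ portals and the two instances have $k_1$ and $k_2$ terminals, then
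\begin{equation}\label{eq:count}
(k_1-2)+(k_2-2)=(k-2)+2p.
\end{equation}

Call a subgraph \emph{framed} if it is connected and contains the shortest path between every two cyclically consecutive terminals.

\begin{observation}\label{obs:glue}
If $H_1$ and $H_2$ are framed subgraphs of the two sides of a split, then $H_1\cup H_2$ is framed and $\mu(H_1\cup H_2)=\mu(H_1)+\mu(H_2)$.
\end{observation}

\begin{proof}
Consecutive terminals of $G$ remain consecutive on one of the sides, so the union is framed. On each side, $P$ is a concatenation of shortest paths between consecutive terminals. Thus $H_1\cap H_2=P$, and the identity follows by counting vertices and edges.
\end{proof}

\subsection{The Algorithm for One Hole and its Analysis}

The algorithm rests on the following lemma, which is proved in Section~\ref{sec:split}.

\begin{lemma}\label{lem:split}
Given a connected one-hole instance whose number $k$ of terminals exceeds a certain constant, one can find in polynomial time a number $0<\theta\le1/5$ and a sequence of splits such that:
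\begin{enumerate}
\item each resulting instance has between $3$ and $(1-\theta)k$ terminals;
\item the splits use at most $\theta k/10$ portals in total; and
\item any two original terminals $a,b$ are the ends of a sequence of vertices in which every two consecutive vertices are terminals of a common resulting instance, and whose consecutive distances sum to at most $\bigl(1+\frac{\theta}{100}k^{-0.01}\bigr)\dist(a,b)$.
\end{enumerate}
\end{lemma}

Let $m=\lceil C\eps^{-100}\rceil$ for a large constant $C$, and assume $k\ge2$. If $k\le m$, return the union of the shortest paths between all pairs of terminals. Otherwise apply Lemma~\ref{lem:split}, recurse on each resulting instance, and return the union of the outputs. By Observation~\ref{obs:glue}, the output is framed and the cycle ranks of the parts add up.

\paragraph{Size Bound.}
We show by induction that the cycle rank is at most $m^4(k-2)^{3/2}$. A shortest path meets a union of $q$ shortest paths in at most $q$ subpaths, so adding it raises the cycle rank by at most $q$. In the base case the cycle rank is therefore at most $k^4$, and it is zero if $k=2$.

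For the inductive step, put $x=k-2$ and $x_j=k_j-2$, where $k_j$ is the number of terminals of the $j$th instance. Then $x_j\le(1-\theta)x$. By~\eqref{eq:count}, $\sum_jx_j\le x+\theta k/5\le(1+\theta/2)x$. Hence
\[
\sum_jx_j^{3/2}\le(1+\theta/2)(1-\theta)^{1/2}x^{3/2}\le x^{3/2}.
\]

\paragraph{Correctness.}
Let $E(y)=\max\{0,(m/2)^{-0.01}-y^{-0.01}\}$. We show that the output is a distance $E(k)$-sparsifier, which suffices because $E(k)\le\eps$. The base case is exact. For $k>m$ we have $(1-\theta)k\ge m/2$, and so
\[
E(k)-E((1-\theta)k)=k^{-0.01}\bigl((1-\theta)^{-0.01}-1\bigr)\ge\tfrac{\theta}{100}k^{-0.01}.
\]
Since $E$ is nondecreasing, the claim follows from item~3 and induction.

\paragraph{Running Time.}
The inequality in the size bound shows that the recursion has at most $k^{3/2}$ leaves. Every inner call has at least two children and works on a subgraph of $G$. The running time is thus polynomial, which proves Theorem~\ref{thm:holes} for $h=1$.

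\subsection{Instances with $O(1)$ Holes}

We prove Theorem~\ref{thm:holes} by induction on $h$. We may assume that $G$ is connected and that every hole has a stub. Let $P$ be the shortest path between two terminals on different holes. Let $Y$ consist of the ends of $P$ and of an $\eps$-cover on $P$ for every terminal. Cut the surface along $P$ and its two stubs, duplicating $P$, and add a stub at both copies of each vertex of $Y$. This gives an $(h-1)$-hole instance $G'$ with $O(k/\eps)$ terminals. Compute a distance $\eps$-sparsifier $H'$ of $G'$ by induction and prune it. By~\eqref{eq:links} it has $q=O(k^{3/2}\eps^{-O(1)})$ links.

Each link maps to a walk in $G$. If the walk meets $P$, replace its part between the first and the last meeting by a subpath of $P$. This does not lengthen it. Let $H$ be the union of $P$ and these walks. The map from $G'$ to $G$ is injective away from the copies of $P$. Hence $H$ arises from $P$ and the images of the nodes by adding at most $2q$ internally disjoint paths or cycles, and $\mu(H)\le2q$.

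Now let $a,b$ be terminals. If their shortest path avoids $P$, it is also a path of $G'$. Otherwise it contains a vertex of $P$, and the cover of $a$ gives $y\in Y$ with $\dist(a,y)+\dist(y,b)\le(1+\eps)\dist(a,b)$. The shortest path from $a$ to $y$ stays on $P$ once it reaches $P$, so it lifts to a path of $G'$ from $a$ to a copy of $y$. The same holds for $b$. The two copies of $y$ have the same image in $H$. In both cases, $\dist_H(a,b)\le e^{2\eps}\dist(a,b)$. \qed

\section{Splitting a One-Hole Instance: Proof of Lemma~\ref{lem:split}}\label{sec:split}

For a terminal $u$, let
\[
I(u)=\{i\in\mathbb Z:\ 2^i\le\dist(u,a)<2^{i+1}\text{ for some terminal }a\}
\]
be the set of scales seen from $u$. There are two cases. All inequalities below assume that $k$ is large enough.

\subsection{The Case of Few Scales}

Suppose that $|I(u)|\le k^{0.9}$ for every $u$. Put $\theta=1/5$ and $\eta=k^{-0.02}$.

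Two terminals divide the cyclic order into two arcs. Call the pair \emph{balanced} if each arc has at least $k/4$ steps. Let $u,u'$ be a closest balanced pair, with shortest path $P$. For each end $v\in\{u,u'\}$ and each $i\in I(v)$, choose portals at spacing $\eta2^i$ on the part of $P$ within distance $2^{i+1}/\eta$ of $v$. Split along $P$. There are at most $4k^{0.9}/\eta^2=4k^{0.94}$ portals, and each side has at most $3k/4+1+4k^{0.94}$ terminals. Items 1 and 2 follow.

For item 3, we need only consider a terminal $a$ strictly inside the longer arc and a terminal $b$ strictly inside the other arc. Let $D=\dist(a,b)$, and let $x\in P$ lie on their shortest path. The longer arc has between $k/2$ and $3k/4$ steps, so $a$ forms a balanced pair with one of its ends, say $u'$. Then $\dist(a,u')\ge\dist(u,u')$, and
\[
\dist(u,x)=\dist(u,u')-\dist(x,u')\le\dist(a,x)\le D.
\]
In particular, $\dist(a,u)\le2D$.

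If $\dist(a,u)\le\eta D$, the sequence $a,u,b$ has length at most $(1+2\eta)D$. Otherwise let $i=\lfloor\log\dist(a,u)\rfloor\in I(u)$. Then $\dist(u,x)\le D<2^{i+1}/\eta$, so some portal or end $y$ of $P$ is within distance $\eta2^i\le2\eta D$ of $x$. The sequence $a,y,b$ has length at most $(1+4\eta)D$. Since $4\eta\le\theta k^{-0.01}/100$, item 3 holds.

\subsection{The Case of Many Scales}

Suppose that $M=|I(u)|>k^{0.9}$ for some $u$. Put $\theta=k^{-0.1}/5$ and $\eta=k^{-0.2}$.

\paragraph{Choosing a cluster.}
Fix a minimum spanning tree of the terminals under $\dist$. Let $C_i$ be the component of $u$ in the forest formed by its edges of length at most $2^i$, and let $m_i$ be the weight of this component. Every terminal outside $C_i$ is at distance greater than $2^i$ from $C_i$. An edge of length $\lambda$ contributes to $m_i$ only if $2^i\ge\lambda$, so $\sum_im_i/2^i\le2k$.

Discard the $\lfloor M/3\rfloor$ smallest and the $\lfloor M/3\rfloor$ largest elements of $I(u)$. Some remaining $i$ has $m_i/2^i\le6k/M\le6k^{0.1}$. Write $C=C_i$ and $\delta=2^i$. The set $C$ contains all terminals within distance $\delta$ of $u$, and none at distance greater than $k\delta$. It therefore contains at least $\lfloor M/3\rfloor$ terminals and misses at least $\lfloor M/3\rfloor-\log k$. Both numbers are at least $k^{0.9}/4$.

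\paragraph{Cutting around the cluster.}
A \emph{gap} is a maximal run of cyclically consecutive terminals outside $C$. For each gap in turn, split the current instance along the shortest path between the two terminals of $C$ next to the gap, with portals at spacing $\eta\delta$. This produces one \emph{pocket} for each gap, and an \emph{inner} instance whose terminals are $C$ and the portals.

The graph $G$ contains a tree of weight at most $m_i$ through the vertices of $C$. The walk around this tree meets the stubs of $C$ in their cyclic order. Hence the splitting paths have total length at most $2m_i$, and there are at most $2m_i/(\eta\delta)\le12k^{0.3}$ portals. Every resulting instance has at most $k-k^{0.9}/4+12k^{0.3}+2$ terminals, and at least three. Items 1 and 2 follow.

\paragraph{Analysis.}
Let $a,b$ be terminals that do not share a resulting instance. We first show that $\dist(a,b)>\delta$. This is clear if one of them is in $C$. Otherwise they lie in different gaps, so each of the two arcs between them contains a terminal of $C$. Some spanning tree edge $cc'$ of $C$, of length at most $\delta$, has one end in each arc. By planarity, the shortest paths from $a$ to $b$ and from $c$ to $c'$ meet. Therefore
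\[
\dist(a,b)+\delta\ge\dist(a,b)+\dist(c,c')\ge\dist(a,c)+\dist(b,c')>2\delta.
\]

We may assume that $a$ lies in a gap, and that either $b\in C$ or the pocket of $b$ is cut off after that of $a$. The shortest path from $a$ to $b$ meets the path that cuts off the pocket of $a$. So this path has a portal or end $y$ with $\dist(a,y)+\dist(y,b)\le\dist(a,b)+2\eta\delta$. If $b\in C$, use the sequence $a,y,b$. Otherwise apply the same argument to $y$, $b$ and the pocket of $b$, obtaining a sequence $a,y,y',b$. Its length is at most $\dist(a,b)+4\eta\delta\le(1+4\eta)\dist(a,b)$. Again $4\eta\le\theta k^{-0.01}/100$, and item 3 holds. \qed

\section{Near-Linear Supports}\label{sec:support}

A set $X$ with $T\subseteq X\subseteq V(G)$ is an \emph{$\eps$-support} for $(G,T)$ if, for every $S\subseteq T$, some connected graph over $X$ contains $S$ and has weight at most $e^\eps\st(S)$.

\begin{theorem}\label{thm:support}
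Every planar instance with $k\ge2$ terminals has an $\eps$-support of size $k\cdot(\log k/\eps)^{O(1)}$. It can be computed in time polynomial in $n$ and $1/\eps$.
\end{theorem}

The proof combines a polynomial bound with a decomposition into cells.

\subsection{A Support of Polynomial Size}

\begin{lemma}\label{lem:poly}
Every planar instance $(G,Y)$ with $|Y|=m$ has an $\eps$-support of size $\poly(m/\eps)$. It can be computed in time polynomial in $n$ and $1/\eps$.
\end{lemma}

\begin{proof}
For each pair $a,b\in Y$, put $\Delta=\dist(a,b)$. Let $Z$ be the tree of shortest paths from $a$ to the vertices of $Y$ within distance $\Delta$ of $a$, so that $w(Z)\le m\Delta$. Cut $G$ open along $Z$, first subdividing $Z$ if it is a single edge. The Euler tour of $Z$ becomes a simple cycle bounding a new face, which we take as the outer face. This is a brick $B$ with $w(\partial B)\le2m\Delta$.

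Apply Theorem~\ref{thm:brick} with accuracy $\eps/m$ and map the output back to $G$. Let $H_{ab}$ be the component of the image that contains $Z$. It has weight at most $\poly(m/\eps)\Delta$. Choose a maximal set $X_{ab}$ of vertices whose pairwise distances in $H_{ab}$ exceed $\delta=\eps\Delta/m$. The balls of radius $\delta/2$ around them are disjoint, so $|X_{ab}|\le1+2w(H_{ab})/\delta=\poly(m/\eps)$. Let $X=Y\cup\bigcup_{a,b}X_{ab}$.

Let $S\subseteq Y$ have $|S|\ge2$, and let $a,b\in S$ attain its diameter. Then $S\subseteq V(Z)$ and $\st(S)\ge\Delta$. Lift each edge of an optimal tree for $S$ to one copy in $B$. Replace the resulting forest by the forest of Theorem~\ref{thm:brick} that connects the same pairs of boundary vertices. Its image in $G$ connects $S$, because every path between vertices of $Z$ is a concatenation of paths that lift to paths between boundary vertices. So $H_{ab}$ contains a tree through $S$ of weight at most $\st(S)+2\eps\Delta$. Prune it with respect to $S$, replace its fewer than $2m$ links by edges, and move each node outside $S$ to a nearest point of $X_{ab}$. This adds at most $4m\delta=4\eps\Delta$. The result is a connected graph over $X$ of weight at most $(1+6\eps)\st(S)$.
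\end{proof}

\subsection{Cells and Spokes}

Let $\Phi$ be a spanning forest of $G$ whose trees are rooted at the terminals, such that the path from each vertex to its root is a shortest path to $T$. This path is the \emph{spoke} of the vertex. Every vertex $x$ of a spoke is at distance exactly $\dist(x,T)$ from the root along the spoke.

\begin{lemma}\label{lem:cells}
The edges of a planar graph with $k$ terminals can be partitioned in polynomial time into $O(k)$ subgraphs, called \emph{cells}, with the following property. For each cell there are at most four spokes that contain all its terminals and all vertices that it shares with other cells.
\end{lemma}

\begin{proof}
Assume $n\ge3$, and add edges to obtain a plane triangulation. The new edges serve only to define faces. Extend $\Phi$ to a spanning tree by $k-1$ \emph{extra} edges. The edges outside this tree form, in the dual, a spanning tree $\mathcal D$ on the faces, of maximum degree three.

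Mark both faces at each extra edge, and one face at each terminal. Then mark every face of degree three in the minimal subtree of $\mathcal D$ that contains the marked faces. At most $6k$ faces are marked. A \emph{region} is either one marked face or a component of $\mathcal D$ after removing the marked faces. There are $O(k)$ regions. At most two edges of $\mathcal D$ leave such a component, since otherwise it would contain the median of three marked faces, which is marked. Give each edge of $G$ to the region of one of its two faces. This defines the cells.

For a marked face, take the spokes of its three vertices. Now let $R$ be an unmarked region, and let $\partial R$ be the set of edges with exactly one face in $R$. Every vertex has even degree in $\partial R$. This set contains no extra edge, and at most two edges outside the spanning tree. Take the spokes of their at most four ends.

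The other edges of $\partial R$ form a subgraph $J\subseteq\Phi$ whose odd-degree vertices are among these ends. For an edge $e\in J$, the degrees in $J$ of the vertices below $e$ in $\Phi$ have an odd sum. So one of the ends lies below $e$, and $e$ lies on its spoke. Thus the chosen spokes contain all vertices of $\partial R$. Finally, a vertex of the cell that is a terminal, or that belongs to another cell, is incident to a face in $R$ and to a face outside $R$. It is therefore a vertex of $\partial R$.
\end{proof}

We will charge the cost of moving points to the following quantity.

\begin{lemma}\label{lem:charge}
Let $F$ be a rooted tree, and let $S\subseteq V(F)$ contain the root and the leaves. Call the vertices of $S$ and the vertices of degree at least three nodes. For a node $v$, let $g(v)$ be the distance in $F$ from $v$ to a nearest descendant in $S$, possibly $v$ itself. Then $\sum_vg(v)\le w(F)$.
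\end{lemma}

\begin{proof}
Replace links by edges. Let $F_v$ be the subtree at $v$, and let $\sigma(v)$ be the sum of $g$ over its nodes. We show by induction that $\sigma(v)+g(v)\le w(F_v)$. Either $g(v)=0$ or $v$ has at least two children. In both cases $2g(v)\le\sum_c(w(vc)+g(c))$, where $c$ ranges over the children. Hence
\[
\sigma(v)+g(v)=2g(v)+\sum_c\sigma(c)\le\sum_c\bigl(w(vc)+g(c)+\sigma(c)\bigr)\le w(F_v).\qedhere
\]
\end{proof}

\subsection{The Construction: Proof of Theorem~\ref{thm:support}}

Apply Lemma~\ref{lem:scales} with $t=k$. Fix $i$ with $T_i\ne\varnothing$, and write $\Delta=2^i$. We construct a set $X_i\supseteq T_i$ of size $|T_i|(\log k/\eps)^{O(1)}$ that has the support property, with error $O(\eps)$, for all $S\subseteq T_i$ with $\Delta/4\le\diam(S)\le2\Delta$. By Lemma~\ref{lem:scales}, the set $T\cup\bigcup_iX_i$ is then an $O(\eps)$-support of the required size.

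Apply Lemma~\ref{lem:cells} with terminal set $T_i$. On each spoke of a cell $\Gamma$, choose as portals the root and, for every $j\ge0$ with $\rho_j=(1+\eps)^j\eps\Delta/k\le2k\Delta$, the first vertex at distance at least $\rho_j$ from the root, if there is one. Let $Y_\Gamma$ be the set of these $O(\eps^{-1}\log(k/\eps))$ portals. Every vertex $x$ on these spokes with $\dist(x,T_i)\le2k\Delta$ has a portal $p_\Gamma(x)\in Y_\Gamma$ within distance
\[
\xi(x)=\eps\dist(x,T_i)+\eps\Delta/k .
\]
For $x\in T_i$ we take $p_\Gamma(x)=x$. Let $X_\Gamma$ be the $\eps$-support for $(G,Y_\Gamma)$ from Lemma~\ref{lem:poly}, and put $X_i=T_i\cup\bigcup_\Gamma X_\Gamma$. The bounds on size and running time are immediate.

\paragraph{Breaking a tree into fragments.}
Let $S$ be as above, and let $F$ be an optimal tree for $S$. Then $\Delta/4\le w(F)\le2k\Delta$. Define nodes and links of $F$ with respect to $S$. Let $B$ consist of $T_i$ and of the vertices that lie in more than one cell. On every link that meets $B$, \emph{mark} the first and the last vertex in $B$. All vertices of $S$ are marked.

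Cut $F$ at the marked vertices into edge-disjoint subtrees, the \emph{fragments}. An unmarked vertex of $F$ in $B$ lies strictly between the two marks of a link. Each fragment is therefore of one of two kinds:
\begin{enumerate}
\item[(a)] the subpath of a link between its two marks; or
\item[(b)] a subtree with no unmarked vertex in $B$. Such a subtree lies in a single cell.
\end{enumerate}
Let $L_K$ be the set of marked vertices of a fragment $K$.

\paragraph{Replacing the fragments.}
For each marked vertex $x$, fix a cell $\Gamma$ that contains it and put $p(x)=p_\Gamma(x)$. Replace a fragment of kind (a), with ends $x,y$, by the edge $p(x)p(y)$. For a fragment $K$ of kind (b) in a cell $\Gamma$, the portals $p_\Gamma(x)$, $x\in L_K$, have Steiner cost at most $w(K)+\sum_{x\in L_K}\xi(x)$. Replace $K$ by a connected graph over $X_\Gamma$ that contains these portals and costs at most $e^\eps$ times as much. Add the edges $p_\Gamma(x)p(x)$, each of weight at most $2\xi(x)$.

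The replacement of each fragment $K$ connects $p(L_K)$, and $p$ fixes $S$. So the union is a connected graph over $X_i$ that contains $S$. Its weight is at most
\[
e^\eps w(F)+O\Bigl(\sum_K\sum_{x\in L_K}\xi(x)\Bigr).
\]

\paragraph{Bounding the error.}
Root $F$ at a vertex of $S$. Charge each pair $(K,x)$ with $x\in L_K$ to the link that contains the edge of $K$ at $x$. A link has at most two marked vertices, each incident to at most two of its edges, so it is charged at most four times. If $x$ lies on a link $Q$ with lower end $v$, then $\dist(x,T_i)\le w(Q)+g(v)$. Different links have different lower ends, and there are fewer than $2k$ links. By Lemma~\ref{lem:charge},
\[
\sum_K\sum_{x\in L_K}\xi(x)\le4\eps\Bigl(w(F)+\sum_vg(v)\Bigr)+8k\cdot\frac{\eps\Delta}{k}\le8\eps\,w(F)+8\eps\Delta\le40\eps\,w(F).
\]
This completes the proof. \qed

\section{Sparsifiers for Edge-Weighted Planar Graphs}\label{sec:boot}

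\subsection{Bootstrapping}

The following lemma holds for either type of sparsifier, distance or Steiner.

\begin{lemma}\label{lem:boot}
Suppose that for every $h$ there is $c\ge1$ such that, for every $h$-hole instance with $b$ terminals and every $0<\eta<1$, an $\eta$-sparsifier of cycle rank $O(b^{3/2}\eta^{-c})$ can be computed in time polynomial in the size of the instance and $1/\eta$. Then every planar instance has an $\eps$-sparsifier of the same type that is a subdivision of a simple graph with $O(k/\eps^{O(1)})$ vertices. This graph can be computed in time $O(n/\eps^{O(1)})$.
\end{lemma}

\begin{proof}
Let $c$ correspond to the number of faces in Theorem~\ref{thm:rdiv}. Put $\gamma=1/(8c)$ and $\rho=(C/\eps)^{1/\gamma}$ for a large constant $C$. We construct graphs $G_1=G,G_2,\dots$, each a topological minor of the previous one. Write $n_j=|V(G_j)|$. We stop as soon as $n_j\le\rho^2k$. Otherwise, put
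\[
r_j=\min\bigl\{\rho j^{2/\gamma},\ \sqrt{n_j/k}\bigr\}\ge\rho,\qquad \eta_j=r_j^{-\gamma},
\]
and divide $G_j$ by Theorem~\ref{thm:rdiv} with $r=r_j$. Keep unchanged every piece that has a terminal which is not a boundary vertex. Replace every other piece by a pruned and suppressed $\eta_j$-sparsifier with respect to its boundary vertices. Let $G_{j+1}$ be the component of the union that contains $T$, keeping only the lightest of any parallel edges.

\emph{Size.} At most $k$ pieces are kept unchanged. They have $O(kr_j)=O(n_j/r_j)$ vertices in total. Each other piece is left with $O(r_j^{3/4}\eta_j^{-c})=O(r_j^{7/8})$ vertices. Hence $n_{j+1}=O(n_jr_j^{-1/8})\le n_j/2$.

\emph{Correctness.} Let $F$ be an optimal tree in $G_j$ for a set of terminals, and let $K$ be a component of its intersection with a replaced piece. All terminals of $K$, and all vertices at which $K$ meets the rest of $F$, are boundary vertices. We can thus replace $K$ by a tree in the sparsifier of the piece that contains the boundary vertices of $K$ and has weight at most $e^{\eta_j}w(K)$. For distance sparsifiers, $F$ and $K$ are paths, and we need to connect only the two ends of $K$. So step $j$ loses a factor of at most $e^{\eta_j}$. The ratio $n_j/k$ at least halves in each step, and it exceeds $\rho^2$ whenever a step is made. Therefore
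\[
\sum_j\eta_j\le\sum_j\rho^{-\gamma}j^{-2}+\sum_j(n_j/k)^{-\gamma/2}=O(\rho^{-\gamma})\le\eps .
\]

\emph{Running time.} Step $j$ takes time $n_j\poly(r_j)$. The total is $\sum_jn2^{-j}\poly(\rho j)=n\poly(\rho)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Theorem~\ref{thm:holes} is the hypothesis of Lemma~\ref{lem:boot} for distances. So every planar instance $(R,X)$ has a distance $\eta$-sparsifier of cycle rank $O(|X|/\eta^{O(1)})$, computable in polynomial time.

Now let $(R,U)$ be a planar instance with $b\ge2$ terminals. Compute an $(\eta/2)$-support $X$ by Theorem~\ref{thm:support}, and then a distance $(\eta/2)$-sparsifier $H$ for $(R,X)$. Given $S\subseteq U$, take the connected graph over $X$ provided by the support, and replace each of its edges by a shortest path in $H$. This shows that $\st_H(S)\le e^\eta\st_R(S)$. Thus $H$ is a Steiner $\eta$-sparsifier, and its cycle rank is
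\[
O\bigl(b\,(\log b/\eta)^{O(1)}\bigr)=O\bigl(b^{3/2}\eta^{-O(1)}\bigr).
\]
This is the hypothesis of Lemma~\ref{lem:boot} for Steiner sparsifiers. Applying the lemma with $\eps/2$ gives the size, the running time and the upper bound in~\eqref{eq:goal}. The lower bound in~\eqref{eq:goal} holds because a subdivision of the output is a subgraph of $G$. \qed

\section{Sparsifiers for Minor-Free Graphs}\label{sec:minor}

This section proves Theorem~\ref{thm:minor}. Hidden constants may depend on $s$. We use three known results.

\begin{theorem}[Borchers--Du~\cite{BD97}]\label{thm:bd}
For every graph, every vertex set $S$ and every $t\ge2$, there are subsets $S_1,\dots,S_q\subseteq S$ of size at most $t$ that form a connected hypergraph on $S$ and satisfy $\sum_j\st(S_j)\le(1+1/\lfloor\log t\rfloor)\st(S)$.
\end{theorem}

\begin{theorem}[{Chang et al.~\cite[Theorem~1.2]{CCL24}}]\label{thm:shortcut}
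For every $\delta>0$, the vertices of a $K_s$-minor-free graph can be partitioned into connected clusters of diameter at most $\delta$ with the following property. Let $\check G$ be obtained by contracting the clusters. For any two vertices $u,v$, there is a path in $\check G$ between their clusters that has $O(\lceil\dist(u,v)/\delta\rceil)$ edges and uses only clusters that meet one shortest $u$--$v$ path.
\end{theorem}

In a graph with linearly ordered vertices, $y$ is \emph{weakly $R$-reachable} from $x$ if $y$ is the least vertex on some $x$--$y$ path with at most $R$ edges.

\begin{theorem}[van den Heuvel et al.~\cite{HOQ17}]\label{thm:wcol}
For $s\ge4$ and $R\ge1$, every $K_s$-minor-free graph has an order in which only $O(R^{s-1})$ vertices are weakly $R$-reachable from each vertex.
\end{theorem}

\paragraph{Construction.}
Put $t=2^{\lceil1/\eps\rceil}$ and apply Lemma~\ref{lem:scales}. Start with $H=\mathcal N$. For each $i$ with $T_i\neq\varnothing$, do the following.

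Apply Theorem~\ref{thm:shortcut} with $\delta=\eps2^i/t$. Let $\lambda=O(t^2/\eps)$ be its bound on the number of edges for pairs at distance at most $t2^{i+1}$. The graph $\check G$ is $K_s$-minor-free, so we can order it by Theorem~\ref{thm:wcol} with $R=4t\lambda$. Choose a center in each cluster. For a vertex $v$, let $c(v)$ be the center of its cluster, and let the \emph{rank} of $v$ be the position of this cluster in the order. Let $W(v)$ be the set of centers of the clusters that are weakly $R$-reachable from the cluster of $v$.

For every $\tau\in T_i$, add the edge $\tau c(\tau)$ to $H$. For every $z\in W(\tau)$ and every $L\subseteq W(z)$ with $|L|\le4t$, add an optimal Steiner tree for $L$ with its links replaced by edges. All edges of $H$ are weighted by $\dist_G$, so $\st_H\ge\st_G$.

\paragraph{Size Bound.}
Each $W(v)$ has size at most $\omega=O(R^{s-1})=2^{O(1/\eps)}$. The number of edges is thus
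\[
O\Bigl(k+\sum_i|T_i|\cdot\omega(\omega+1)^{4t}\,t\Bigr)=k\cdot2^{2^{O(1/\eps)}}.
\]

\paragraph{Correctness.}
By Theorem~\ref{thm:bd} and Lemma~\ref{lem:scales}, it suffices to show that $\st_H(S)\le(1+O(\eps))\st_G(S)$ when $S\subseteq T_i$, $|S|\le t$ and $2^{i-2}\le\diam(S)\le2^{i+1}$.

Take an optimal tree for $S$ and replace its links by edges. Each edge $uv$ has weight at most $t2^{i+1}$, so Theorem~\ref{thm:shortcut} gives a path in $\check G$ with at most $\lambda$ edges. The least cluster on this path contains a vertex $x$ of a shortest $u$--$v$ path. Subdivide $uv$ by a node placed at $x$. We obtain a tree $F$ of weight $\st_G(S)$ with at most $4t$ nodes, several of which may be placed at the same vertex. Each edge of $F$ corresponds to a path in $\check G$ with at most $\lambda$ edges whose least cluster is at one of its ends. Concatenating these paths shows:
\begin{equation}\label{eq:reach}
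\text{if $v$ has least rank on the path of $F$ from $u$ to $v$, then $c(v)\in W(u)$.}
\end{equation}

Call a node $v$ \emph{exposed} if it has least rank on the path of $F$ from some $\tau\in S$ to $v$. All nodes of $S$ are exposed. Cut $F$ at the exposed nodes into fragments. Let $K$ be a fragment, and let $L_K$ be its set of exposed nodes, which are its leaves. Let $z\in L_K$ have the greatest rank, and let $\tau\in S$ witness that $z$ is exposed.

We claim that every unexposed node of $K$ has greater rank than $z$. Otherwise, let $y$ be an unexposed node of $K$ of least rank. Its rank is at most that of $z$, so no node on the path from $\tau$ to $z$ has smaller rank than $y$. The same is true on the path from $z$ to $y$, whose inner nodes are unexposed nodes of $K$. These two paths contain the path from $\tau$ to $y$. So $y$ is exposed, a contradiction.

By the claim, each $x\in L_K$ has least rank on the path from $z$ to $x$. Now~\eqref{eq:reach} gives
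\[
c(L_K)\subseteq W(z)=W(c(z))\qquad\text{and}\qquad c(z)\in W(\tau).
\]
Hence $H$ contains an optimal tree for $c(L_K)$, and it weighs at most $w(K)+|L_K|\delta$. These trees, together with the edges $\tau c(\tau)$ for $\tau\in S$, connect $S$. As $\sum_K|L_K|\le8t$, their total weight is at most
\[
\st_G(S)+9t\delta=\st_G(S)+9\eps2^i\le(1+36\eps)\st_G(S).
\]
This proves Theorem~\ref{thm:minor}. \qed

\section{Applications: Proof of Corollary~\ref{cor:app}}

Let $H$ be the graph of Theorem~\ref{thm:main}, and let $F\subseteq G$ be an optimal solution. For each class $S$ of $\pi(F)$, take an optimal tree for $S$ in $H$. The union of these trees has weight at most $(1+\eps)w(F)$. Its partition is $\pi(F)$ or a coarsening of it, so its penalty is no larger. The optimum in $H$ is therefore at most $1+\eps$ times the optimum in $G$. Conversely, expanding the edges of a solution in $H$ into their paths gives a solution in $G$ with the same weight and the same partition. \qed

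\appendix

\section{Lower Bounds: Proof of Theorem~\ref{thm:lower}}

\subsection{Exact Costs in Planar Graphs}

Put $d=k-2$, $N=2\cdot10^d$, $Q=N+1$ and $\delta_j=10^{d-j}$. Define
\[
A_0=\{10^d\},\qquad A_j=\{x-2\delta_j,\ x+\delta_j:\ x\in A_{j-1}\}\quad(1\le j\le d).
\]
By induction, $A_j$ consists of $2^j$ integers between $1$ and $N$, any two of which differ by at least $3\delta_j$. Choose an arbitrary bit $\beta_y$ for every $y\in A_d$.

The graph has horizontal paths $L_1,\dots,L_d$, each with vertices at positions $0,\dots,N$, and one further vertex $z$ below them. Every edge of $L_j$ has weight $Q^{2(d-j)+2}$. For each $y\in A_j$, a \emph{vertical} edge joins position $y$ of $L_j$ to position $y$ of $L_{j+1}$, or to $z$ if $j=d$. Its weight is $Q^{2d+1}+(N-y)Q^{2(d-j)+1}$, plus $\beta_y$ if $j=d$. The terminals are $z$, the vertex $a_0$ at position $y_0=10^d$ of $L_1$, and the vertices $a_j$ at position $0$ of $L_j$ for $1\le j\le d$. The graph is planar, and all terminals lie on the outer face.

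Let $S$ contain $a_0$ and $z$. A tree for $S$ needs a vertical edge below each $L_j$. Suppose that it has exactly one, at position $y_j$, and that it is minimal. Then it meets $L_j$ in the shortest interval that contains $y_{j-1}$, $y_j$, and also $0$ if $a_j\in S$. Let $\alpha_j$ be the length of this interval. The weight of the tree is $dQ^{2d+1}$ plus the number with base-$Q$ digits
\[
\alpha_1,\ N-y_1,\ \dots,\ \alpha_d,\ N-y_d,\ \beta_{y_d}.
\]
This is less than $(d+1)Q^{2d+1}$, so an optimal tree has no further vertical edge, and it minimizes these digits lexicographically.

If $a_j\notin S$, then $\alpha_j=|y_j-y_{j-1}|$, which is minimized only by $y_j=y_{j-1}+\delta_j$. If $a_j\in S$, then $\alpha_j=\max\{y_{j-1},y_j\}$, which is minimized by every $y_j\le y_{j-1}$. The next digit selects the largest of these, $y_j=y_{j-1}-2\delta_j$. Both statements use that distinct points of $A_{j-1}$ are at least $30\delta_j$ apart. Hence the $2^d$ choices of $S$ lead to the $2^d$ different values of $y_d$, and $\st(S)\bmod Q=\beta_{y_d}$. The data structure thus determines all $2^{k-2}$ bits. \qed

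\subsection{Approximate Costs in General Graphs}

Let $\mathcal F$ be an arbitrary family of $t$-element subsets of $T$. Join every two terminals by an edge of weight $2$. For each member of $\mathcal F$, add a new vertex joined to its elements by edges of weight $1$.

Let $|S|=t$. If $S\in\mathcal F$, then $\st(S)\le t$. Suppose that $S\notin\mathcal F$. A tree for $S$ with no other vertex has weight $2(t-1)\ge t+1$. A tree with one other vertex has $t$ edges, not all of weight $1$. A tree with more vertices has at least $t+1$ edges. Thus $\st(S)\ge t+1>(1+\eps)t$. The answers therefore determine $\mathcal F$, for which there are $2^{\binom kt}$ choices. \qed

\end{document}
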